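# Higher genus extensions of Frobenius manifolds: obstructions in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract**

A germ of Frobenius manifold determines a Cohomological Field Theory in genus zero. Manin asked in 1998 which germs admit an extension to genus $\le g$. Semisimple germs always do, and along caustics where two idempotents merge the only obstruction lies in genus one. We prove that in general a new obstruction appears in every genus. For each $g\ge2$ we construct a generically semisimple Frobenius manifold of dimension $24(g-1)$ which extends to genus $g-1$ and has no extension to genus $g$. We also give a necessary and sufficient condition for an arbitrary generically semisimple germ to extend to a given genus.

**Contents**

§0. Introduction

§1. Field theories of bounded genus

§2. The extension criterion

§3. Conical Frobenius manifolds

§4. From linear data to conical manifolds

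§5. Spectra

References

## §0. Introduction

**0.1. The extension problem.** Our Frobenius manifolds ([D], [M2]) are complex analytic and purely even. Such a manifold $M$ has a flat metric $\eta$, a multiplication $\circ$ with potential $\Phi$, a flat identity $e$, and an Euler field $E$ with $\mathrm{Lie}_E(\circ)=\circ$ and $\mathrm{Lie}_E(\eta)=(2-d)\eta$. The number $d$ is the *charge*. We put
$$N=\dim M,\qquad U=E\circ,\qquad q=1-\nabla E,\qquad \mu=q-\tfrac d2 .$$
The operator $U$ is self-adjoint, $\mu$ is skew, and $\mu e=-\frac d2e$. The *caustic* is the set of points where $\circ$ is not semisimple.

The derivatives of $\Phi$ of order $\ge3$ at a point $m$ are the integrals of a unique system of cohomology classes on the spaces $\overline{\mathcal M}_{0,n}$ satisfying the gluing axioms of [KM]. We say that $(M,m)$ *extends to genus $g$* if this system can be completed by classes on $\overline{\mathcal M}_{h,n}$, $1\le h\le g$, so that these axioms still hold. The new classes are not required to be homogeneous, convergent, or compatible with the identity.

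Quantum cohomology comes with such an extension for all $g$. Manin ([M1], 0.1) asked which abstract Frobenius manifolds have this property, and how to construct the extension. His motivation was the Mirror Problem, since a manifold which does not extend cannot be quantum cohomology. The following is known.

*(i) A semisimple germ extends to all genera.*

This is due to Givental [Giv] and Teleman [T]. The classes are given by an explicit sum over graphs, whose terms have poles on the caustic.

*(ii) There is an obstruction in genus one.*

The genus one potential must solve Getzler's equation [Ge]. On the semisimple locus a solution is the $G$-function of Dubrovin and Zhang [DZ]. Where only two idempotents merge, the multiplication has one of the types $I_2(n)\times A_1^{N-2}$, $n\ge3$. Hertling ([H], Theorem 6.3) proved that $G$ is holomorphic there iff $n=3$.

*(iii) For $n=3$ the germ extends to all genera.*

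Milanov [Mi] proved the corresponding statement for the correlators of K. Saito's manifolds, and Janda [J] proved it for cohomology classes in general.

Thus, when only two idempotents merge, extension to genus one implies extension to all genera.

**0.2. Results.** Our main theorem says that in general no genus has this property.

**0.2.1. Theorem.** *For every $g\ge2$ there is a generically semisimple germ of Frobenius manifold of dimension $24(g-1)$, with smooth caustic, such that:*

*a) it extends to genus $g-1$, and the extension can be chosen homogeneous and with unit;*

*b) it does not extend to genus $g$.*

Together with (ii), this shows that the classes of germs extending to genus $0,1,2,\dots$ form a strictly decreasing chain. So the genus zero parts of Cohomological Field Theories cannot be characterized by conditions coming from moduli spaces of bounded genus.

In these examples all $N$ idempotents merge along the caustic. In [J] the normal form $I_2(n)\times A_1^{N-2}$ is quoted for every smooth point of the caustic, which would exclude such examples. However, that normal form requires the hypothesis that only two idempotents merge: cf. [H], [Re].

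To prove b) we must exclude all extensions, and Teleman's classification does not do this. It rests on the stable cohomology of moduli spaces and needs the classes of all genera. We use instead the following criterion. The Givental–Teleman classes $\Omega^M_{h,n}$, recalled in 1.2, are meromorphic on $M$.

**0.2.2. Theorem.** *Let $(M,m)$ be generically semisimple and $1\le g\le\infty$. Then $(M,m)$ extends to genus $g$ iff all $\Omega^M_{h,n}$ with $h\le g$ are holomorphic at $m$. In this case their values at $m$ form the only homogeneous extension with unit.*

Our examples are *conical* in the sense of 3.1. The main requirement is that, besides the coordinate along $e$, exactly one flat coordinate has positive degree. Denote this degree by $1/a$.

**0.2.3. Theorem.** *A conical germ extends to genus one iff*
$$\operatorname{tr}\mu^2=\frac{Nd}{12}. \tag{0.1}$$
*If (0.1) holds, the germ extends to every genus $h$ with $(h-1)\,a\,(3-d)<1$. In particular, for $d\ge3$ it extends to all genera.*

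The examples of Theorem 0.2.1 have $a(3-d)=1/(g-1)$, so they attain this bound. We also obtain conical germs with $d=3$ which extend to all genera. Hence the local type in (iii) is not necessary for extension.

We give no criterion for manifolds which are nowhere semisimple. We also do not know whether the genus of the first obstruction is bounded in terms of $N$.

**0.3. Plan of the paper.** In §1 we fix conventions and collect the published results that we use.

In §2 we prove Theorem 0.2.2. We show that the freedom in the choice of an extension has positive weight with respect to the Euler field. It therefore cannot cancel a pole of the homogeneous classes.

In §3 we prove Theorem 0.2.3. Homogeneity bounds the order of the pole of the genus $h$ potential by $(h-1)a(3-d)$, and this order is an integer. The main work is to pass from potentials to classes. The comparison of Euler degrees with poles comes from [PPZ] and [J], where it is used in the opposite direction to produce tautological relations.

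In §4 we construct conical manifolds from linear data with a cyclic symmetry, and show that the first pole permitted by homogeneity does occur. In §5 we solve the Diophantine equation (0.1) and finish the proof.

## §1. Field theories of bounded genus

**1.1. Definitions.** Let $H$ be the space of flat vector fields near $m$, and $\Lambda$ a commutative $\mathbf C$-algebra. A *Cohomological Field Theory (CohFT) of genus $\le g$* over $\Lambda$ is a family of $S_n$-equivariant maps
$$\Omega_{h,n}:H^{\otimes n}\to H^{\mathrm{ev}}(\overline{\mathcal M}_{h,n},\Lambda),\qquad h\le g,\quad 2h-2+n>0 .$$
The pullback of $\Omega_{h,n}$ to $\overline{\mathcal M}_{h-1,n+2}$, resp. to $\overline{\mathcal M}_{h_1,n_1+1}\times\overline{\mathcal M}_{h_2,n_2+1}$, must be the contraction of $\Omega_{h-1,n+2}$, resp. of $\Omega_{h_1,n_1+1}\otimes\Omega_{h_2,n_2+1}$, with $\eta^{-1}$.

We write $\Omega^p$ for the component in $H^{2p}$, and $\pi$ for forgetful maps. The theory is *with unit* if $\Omega_{h,n+1}(\dots,e)=\pi^*\Omega_{h,n}(\dots)$.

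A CohFT over $\mathbf C$ can be shifted by the generic element $x=\sum x_\alpha\partial_\alpha$ of $H$. The classes
$$\sum_{i\ge0}\frac1{i!}\,\pi_*\Omega_{h,n+i}(v_1,\dots,v_n,x,\dots,x)$$
form a CohFT over $\mathbf C[[x]]$, which we denote by the same letter. It satisfies
$$X\,\Omega_{h,n}(v_1,\dots,v_n)=\pi_*\Omega_{h,n+1}(v_1,\dots,v_n,X) \tag{1.1}$$
for all $v_i\in H$ and all vector fields $X$.

On families of classes depending on $x$ define the *Euler operator*
$$(\mathcal E\Omega)^p_{h,n}(v_1,\dots,v_n)=\bigl(E+p-(h-1)d\bigr)\Omega^p_{h,n}(v_1,\dots,v_n)-\sum_i\Omega^p_{h,n}(v_1,\dots,qv_i,\dots,v_n). \tag{1.2}$$
Since $(q\otimes1+1\otimes q)\eta^{-1}=d\,\eta^{-1}$, it commutes with the first contraction above and satisfies the Leibniz rule for the second. Since $[X,E]=(1-q)X$ for $X\in H$, it preserves the property (1.1). A theory is *homogeneous* if $\mathcal E\Omega=0$.

**1.2. Givental–Teleman classes.** Call a point of $M$ *tame* if $U$ has simple spectrum there. On a generically semisimple manifold tame points are dense. At a tame point the equations
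$$[R_{i+1},U]=(i+\mu)R_i,\qquad R_0=1, \tag{1.3}$$
have a unique solution $R(z)=\sum R_iz^i$. It satisfies $R(z)R^*(-z)=1$, so that $R_1$ is self-adjoint.

For a CohFT $\Theta$ define $R.\Theta$ as in [PPZ], §2. It is the sum over stable graphs $\Gamma$, with weights $1/|\mathrm{Aut}\,\Gamma|$, of the pushforwards of the following classes.

- A leg carries $R^{-1}(\psi)=1-R_1\psi+\dots$
- An edge carries $\bigl(1-R^{-1}(\psi')\otimes R^{-1}(\psi'')\bigr)\eta^{-1}/(\psi'+\psi'')=(R_1\otimes1)\eta^{-1}+\dots$
- A vertex carries $\sum_i\frac1{i!}\pi_*\Theta(\dots,T(\psi),\dots,T(\psi))$ with $i$ additional points, where $T(z)=z\,(e-R^{-1}(z)e)=z^2R_1e+\dots$

By [PPZ], $R.\Theta$ is again a CohFT. The formula and its verification in genus $h$ use only genera $\le h$, so this holds for theories of bounded genus too.

Let $\omega$ be the CohFT of degree zero classes defined by the Frobenius algebra $(H,\circ,\eta)$. Put $\Omega^M=R.\omega$.

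**1.2.1. Theorem** ([Giv]; [T], Theorem 1 and §§7–8). *On the tame locus, $\Omega^M$ is a homogeneous CohFT of all genera with unit. It satisfies (1.1), and its genus zero part is that of $M$.*

In a flat frame, the entries of $R_i$ are polynomials in the entries of $U$ and $\mu$ divided by powers of the discriminant of $U$. So $\Omega^M$ is meromorphic on $M$, with poles only where this discriminant vanishes.

Put $\theta(v)=\int\Omega^M_{1,1}(v)$. The graph sum gives
$$\theta(v)=\tfrac1{24}\operatorname{tr}\bigl((v\circ R_1e-R_1v)\circ\bigr)+\tfrac12\operatorname{tr}\bigl(R_1(v\circ)\bigr).$$
From (1.3) we get $\operatorname{tr}R_1=-\operatorname{tr}\mu R_1=0$ and $\operatorname{tr}R_1U=-\operatorname{tr}\mu R_1U=-\frac12\operatorname{tr}\mu^2$. This recovers the formulas of [DZ]:
$$\theta(e)=0,\qquad \theta(E)=\frac{Nd}{48}-\frac14\operatorname{tr}\mu^2. \tag{1.4}$$

**1.3. Cohomological tools.** Let $f:C\to S$ be a proper family of connected curves. Assume that $\mathbf Q_S\to Rf_*\mathbf Q$ splits. A section of $f$ gives a splitting. For a smooth family of genus $h\ge2$, so does integration against the relative canonical class divided by $2h-2$.

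Then $Rf_*\mathbf Q=\mathbf Q\oplus K$ with $K$ in degrees $\ge1$. The Künneth formula for the fiber power gives
$$H^i(C^l_S)=\bigoplus_{I\subset\{1,\dots,l\},\ |I|\le i}H^i(S,K^{\otimes I}). \tag{1.5}$$
The summand indexed by $I$ is pulled back from $C_S^I$.

We also use two facts from mixed Hodge theory ([De], II.3.2 and III.8.1–8.2). With rational coefficients they apply to moduli stacks of curves.

(W1) Let $X$ be a dense open subset of a smooth proper $\overline X$. The image of $H^i(\overline X)\to H^i(X)$ is $W_iH^i(X)$. The kernel is spanned by Gysin images from resolutions of the components of $\overline X\setminus X$.

(W2) Let $Y$ be proper. Let $Y'\to Y$ and $Y''\to Y'\times_YY'$ be surjective, with $Y'$ and $Y''$ smooth and proper. Then pullback identifies $H^i(Y)/W_{i-1}$ with the space of classes in $H^i(Y')$ whose two pullbacks to $Y''$ agree.

## §2. The extension criterion

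**2.1. Classes compatible with a semisimple multiplication.** In this section we use only classes with $n\ge1$. Their gluing axioms and graph sums do not involve $n=0$.

Fix $h\ge1$. Call a boundary divisor of $\overline{\mathcal M}_{h,n}$ a *tail divisor* if it has the form $D_I=\overline{\mathcal M}_{h,n-|I|+1}\times\overline{\mathcal M}_{0,|I|+1}$. Let $\pi_1:\overline{\mathcal M}_{h,n}\to\overline{\mathcal M}_{h,1}$ forget all points except the first.

**2.1.1. Lemma.** *Let $\mathcal A$ be a finite-dimensional commutative semisimple algebra over a field $\mathbf K\supset\mathbf C$. Let $\delta_n:\mathcal A^{\otimes n}\to H^{2p}(\overline{\mathcal M}_{h,n},\mathbf K)$, $n\ge1$, be $S_n$-equivariant maps. Assume that $\delta_n$ pulls back to zero on all non-tail boundary divisors, and that*
$$\delta_n(v_1,\dots,v_n)|_{D_I}=\delta_{n-|I|+1}\Bigl((v_i)_{i\notin I},\ \prod_{i\in I}v_i\Bigr)\otimes1 .$$
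*Then $\delta_n(v_1,\dots,v_n)=\pi_1^*\delta_1(v_1\cdots v_n)$.*

**Proof.** After extending scalars we may assume that $\mathcal A$ is spanned by idempotents. Label the points $x_0,\dots,x_l$. Let $Y_l$ be the $l$-th fiber power of the universal curve over $\overline{\mathcal M}_{h,1}$. Let $\rho:\overline{\mathcal M}_{h,l+1}\to Y_l$ be the surjection whose $i$-th component keeps only $x_0$ and $x_i$.

*Step 1: descent to $Y_l$.* A point of $Y_l$ is a stable curve $(C,x_0)$ with $l$ arbitrary further points. Its preimages are obtained by inserting a stable curve of genus zero at each smooth point carrying at least two of the $x_i$, and at each node carrying at least one.

So any two preimages lie in the image of one gluing map $\xi:Z\times F\to\overline{\mathcal M}_{h,l+1}$, with the same $Z$-coordinate. Here $F$ is the product of the moduli spaces of the inserted curves, and $\rho\xi$ factors through $Z$. Hence finitely many spaces $Z\times F\times F$ cover the fiber square of $\rho$.

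If something is inserted at a node, then $\xi$ factors through a non-tail divisor, and $\xi^*\delta_{l+1}=0$. Otherwise $\xi$ only attaches rational tails, and $\xi^*\delta_{l+1}$ is pulled back from $Z$. By (W2), we get $\delta_{l+1}=\rho^*\bar\delta_l$ for a unique
$$\bar\delta_l(v_0;v_1,\dots,v_l)\in H^{2p}(Y_l,\mathbf K)/W_{2p-1}.$$
By uniqueness, the restriction of $\bar\delta_l$ to the locus $x_i=x_j$ is $\bar\delta_{l-1}$ with $v_iv_j$ at the merged point.

*Step 2: alternating sums.* Let $\phi_i:Y_l\to Y_l$ replace $x_i$ by $x_0$. By analogy with the modified diagonals of [GS], put
$$\Psi_l=(1-\phi_1^*)\cdots(1-\phi_l^*)\,\bar\delta_l .$$
Apply (1.5) with the splitting given by the section $x_0$. The operator $\prod(1-\phi_i^*)$ projects onto the summand $I=\{1,\dots,l\}$. Hence $\Psi_l=0$ for $l>2p$.

Suppose that $\Psi_{l+1}=0$ and $l\ge1$. Restricting this equation to $x_l=x_{l+1}$, we find
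$$\Psi_l(v_0;\dots,vv')=\Psi_l(v_0v;\dots,v')+\Psi_l(v_0v';\dots,v).$$
For an idempotent $v=v'$ this reads $\Psi_l(v_0;\dots,v)=2\Psi_l(v_0v;\dots,v)$. Replacing $v_0$ by $v_0v$ shows that the right hand side vanishes. So $\Psi_l=0$, and by descending induction this holds for all $l\ge1$.

Now expand $\Psi_l=0$ and use ascending induction on $l$. Each term $\prod_{i\in I}\phi_i^*\,\bar\delta_l$ with $I\ne\emptyset$ is the pullback of $\bar\delta_0(v_0\cdots v_l)$. The signs of these terms add up to $-1$. Hence $\bar\delta_l$ equals the same pullback. ∎

**2.2. Infinitesimal deformations.** Let $(M,m)$ be generically semisimple, with flat coordinates $x$ centered at $m$. Let $\mathbf K$ be the fraction field of $\mathbf C[[x]]$. Then $(H\otimes\mathbf K,\circ)$ is semisimple, and $R$ and $\Omega^M$ are defined over $\mathbf K$.

An *infinitesimal deformation in genus $h$* is a family of equivariant maps $\delta_n:H^{\otimes n}\to H^{\mathrm{ev}}(\overline{\mathcal M}_{h,n},\mathbf K)$, $n\ge1$, such that:

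a) $\delta_n$ pulls back to zero on the non-tail boundary divisors;

b) on $D_I$ it is the contraction of $\delta_{n-|I|+1}$ with $\Omega^M_{0,|I|+1}$;

c) it satisfies (1.1).

We extend the $\delta_n$ by $\mathbf K$-linearity. By 1.1, the operator $\mathcal E$ preserves the space of infinitesimal deformations.

**2.2.1. Proposition.** *The operator $\prod_{p=1}^{3h-2}(\mathcal E-p)$ annihilates every infinitesimal deformation in genus $h$.*

**Proof.** Suppose that $\delta$ vanishes in degrees $<p$. Then $\delta^p$ satisfies the assumptions of Lemma 2.1.1, so
$$\delta^p_n(v_1,\dots,v_n)=\pi_1^*\beta(v_1\circ\dots\circ v_n),\qquad \beta:=\delta_1^p .$$
For $p=0$ condition a) gives $\beta=0$. For $p>3h-2=\dim\overline{\mathcal M}_{h,1}$ we also have $\beta=0$. It therefore suffices to show that $(\mathcal E-p)\delta$ vanishes in degree $p$. By the Lemma, we may check this for $n=1$.

The sum $\omega+\varepsilon\delta^p$ is a CohFT of genus $\le h$ over $\mathbf K[\varepsilon]/(\varepsilon^2)$. Write
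$$R.(\omega+\varepsilon\delta^p)=\Omega^M+\varepsilon\delta' .$$
Then $\delta'$ satisfies a) and b), and agrees with $\delta$ in degrees $\le p$. So the Lemma applies to $(\delta-\delta')^{p+1}$. In particular, its member with $n=2$ is pulled back from $\overline{\mathcal M}_{h,1}$ and has zero pushforward. Condition c) now gives
$$E\,\beta(v)=\pi_*\delta'^{\,p+1}_2(v,E),\qquad v\in H .$$

Only graphs with a vertex of genus $h$ contribute to $\delta'$. Omitting $\pi_1^*$, we have
$$\delta'^{\,p+1}_2(v,w)=\kappa_1\,\beta(v\circ w\circ R_1e)-\psi_1\,\beta(R_1v\circ w)-\psi_2\,\beta(v\circ R_1w)+[D_{\{1,2\}}]\,\beta(R_1(v\circ w)).$$
The pushforwards of $\kappa_1,\psi_1,\psi_2,[D_{\{1,2\}}]$ to $\overline{\mathcal M}_{h,1}$ are $2h-1,\ 1,\ 2h-1,\ 1$. Put $w=E=Ue$ and use $[R_1,U]=\mu$. We obtain
$$E\,\beta(v)=\beta(\mu v)-(2h-1)\,\beta(v\circ\mu e)=\beta(qv)+(h-1)d\,\beta(v).$$
By (1.2), this says that $(\mathcal E\delta)_1^p=p\,\delta_1^p$. ∎

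**2.3. Proof of Theorem 0.2.2.** If the classes $\Omega^M_{h,n}$, $h\le g$, are holomorphic at $m$, then by continuity their values form a homogeneous extension with unit.

Conversely, let $\Omega$ be any extension, shifted so that it is defined over $\mathbf C[[x]]$. We prove the following by induction on $h\le g$.

$(*)$ *The family $\Omega_h=(\Omega_{h,n})_{n\ge1}$ is annihilated by a nonzero polynomial in $\mathcal E$ with roots in $\mathbf Z_{\ge0}$. Its component with generalized eigenvalue $0$ is $\Omega^M_h$.*

For $h=0$ we have $\Omega_0=\Omega^M_0$. Let $h\ge1$. The pullbacks of $\Omega_h$ to non-tail divisors are contractions of classes of smaller genus. By induction and the Leibniz rule, they are all annihilated by a single polynomial $P(\mathcal E)$ with roots in $\mathbf Z_{\ge0}$. Since $\mathcal E\Omega_0=0$, the family $P(\mathcal E)\Omega_h$ is an infinitesimal deformation. Proposition 2.2.1 gives the first assertion of $(*)$.

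Let $\Omega_h^{(0)}$ be the component with generalized eigenvalue $0$. All eigenvalues involved are nonnegative, so the zero component of a contraction is the contraction of the zero components. By induction, $\Omega_h^{(0)}-\Omega_h^M$ is therefore an infinitesimal deformation. It is annihilated by a power of $\mathcal E$, so it vanishes by Proposition 2.2.1. This proves $(*)$.

Now $\Omega_h^{(0)}$ is obtained from $\Omega_h$ by applying a polynomial in $\mathcal E$. Hence the coefficients of $\Omega^M_{h,n}$, $n\ge1$, lie in $\mathbf C[[x]]$. A meromorphic germ lying in $\mathbf C[[x]]$ is holomorphic, because completion is faithfully flat. The case $n=0$ follows from $\pi^*\Omega^M_{h,0}=\Omega^M_{h,1}(e)$ and the injectivity of $\pi^*$.

Finally, a homogeneous extension equals its own zero component. This proves uniqueness. ∎

## §3. Conical Frobenius manifolds

**3.1. One coordinate of positive degree.**

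**3.1.1. Definition.** *A germ $(M,0)$ is called conical if it has flat coordinates $x_0,t,y_1,\dots,y_{N-2}$, centered at $0$, such that $e=\partial/\partial x_0$,*
$$E=x_0\frac{\partial}{\partial x_0}+\frac ta\,\frac{\partial}{\partial t}+\sum_\alpha(1-q_\alpha)\,y_\alpha\frac{\partial}{\partial y_\alpha},\qquad a\ge2,\quad q_\alpha\ge1, \tag{3.1}$$
*and the points $(0,t,0)$ with small $t\ne0$ are tame.*

We write $\partial_t,\partial_\alpha$ for the coordinate fields, and put
$$\nu=a(3-d).$$
We will repeatedly use the following consequence of (3.1):
$$\text{if a monomial } t^wy^I \text{ has } E\text{-degree } D,\ \text{then } w\ge aD. \tag{3.2}$$

The discriminant of $U$ is independent of $x_0$, has degree $N(N-1)$, and is nonzero on the $t$-axis. By (3.2), it is a power of $t$ times a unit. So $\Omega^M$ can have poles only along $t=0$. It is independent of $x_0$, by (1.1) and the unit axiom.

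For $v=\partial_t$ or $\partial_\alpha$ and $i\ge1$, the trace of $(v\circ)^i$ has positive degree and is therefore divisible by $t$. So the caustic is exactly $\{t=0\}$, and the tangent algebras along it are local.

**3.2. Classes of small degree.** The argument below for $h\ge2$ is well known: cf. [CLP].

**3.2.1. Lemma.** *Let $h\ge1$ and $(h,n)\ne(1,1)$. Distinguish $l>2c$ of the $n$ marked points. Then $H^{2c}(\overline{\mathcal M}_{h,n})$ is spanned by pushforwards from boundary divisors and by pullbacks along the maps forgetting one distinguished point.*

**Proof.** The case $c=0$ is clear. For $h=1$ and $c>0$ the statement follows from Petersen's theorem [P] that the even cohomology of $\overline{\mathcal M}_{1,n}$ is spanned by classes of strata.

Let $h\ge2$, and let $C\to S=\mathcal M_{h,n-l}$ be the universal curve. By (1.5), $H^{2c}(C^l_S)$ is spanned by pullbacks along the $l$ projections to $C^{l-1}_S$. By strictness, the same is true of $W_{2c}$.

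Restrict to the open subset $\mathcal M_{h,n}\subset C^l_S$ and apply (W1). Every class in $H^{2c}(\overline{\mathcal M}_{h,n})$ then agrees on $\mathcal M_{h,n}$ with a sum of pullbacks of the required kind. The difference comes from the boundary. ∎

**3.3. Proof of Theorem 0.2.3.** If the germ extends to genus one, then $\theta$ is holomorphic by Theorem 0.2.2. Since $E(0)=0$, formula (1.4) gives (0.1).

Assume (0.1). We prove that $\Omega^M_{h,n}$ is holomorphic whenever $h\ge1$ and $(h-1)\nu<1$. We use induction on $h$, and for fixed $h$ on $n$. The classes of genus zero are holomorphic.

*The case $(h,n)=(1,1)$.* The degree zero part $\omega_{1,1}$ is holomorphic, so we only have to consider $\theta$. We have $\theta(e)=0$. The function $\theta(\partial_\alpha)$ has degree $q_\alpha-1$. By (3.2) it is holomorphic, and it is divisible by $t$ if $q_\alpha>1$. The equation $\theta(E)=0$ reads
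$$\frac ta\,\theta(\partial_t)=\sum_\alpha(q_\alpha-1)\,y_\alpha\,\theta(\partial_\alpha).$$
Hence $\theta(\partial_t)$ is holomorphic too.

*The remaining cases.* Take coordinate fields $v_1,\dots,v_n$, and denote their $q$-eigenvalues by $q(v_i)$. If one of them is $e$, use the unit axiom and induction. Otherwise let $l$ be the number of the $v_i$ equal to $\partial_t$.

Let $P$ be the polar part in $t$ of $(\Omega^M)^p_{h,n}(v_1,\dots,v_n)$, and put $c=3h-3+n-p$. By (1.2), this class has $E$-degree $D=(h-1)d+\sum q(v_i)-p$. We have
$$aD=ac-(h-1)\nu+a\sum_i\bigl(q(v_i)-1\bigr)\ \ge\ ac-(h-1)\nu-l\ >\ 2c-1-l .$$
Suppose that $P\ne0$. Then (3.2) gives $-1\ge aD$, whence $l>2c$. So Lemma 3.2.1 applies, with the points carrying $\partial_t$ distinguished.

By the gluing axioms and induction, $P$ pulls back to zero on every boundary divisor. Next let $\pi$ forget a distinguished point. By (1.1), $\pi_*P$ is the polar part of the $t$-derivative of a class which is holomorphic by induction. So $\pi_*P=0$.

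Thus $P$ is orthogonal to all of $H^{2c}(\overline{\mathcal M}_{h,n})$. Poincaré duality gives $P=0$, a contradiction. ∎

## §4. From linear data to conical manifolds

**4.1. Linear data.** We use the following existence and uniqueness theorem ([D], Lecture 3; [HM], Theorem 4.5).

*Let $H$ be a finite-dimensional complex vector space with a nondegenerate symmetric form $\eta$. Let $U$ be a self-adjoint operator with simple spectrum, $\mu$ a skew operator, and $e$ a cyclic vector for $U$ with $\mu e=-\frac d2e$. Then there is a unique germ $(M,m)$ of Frobenius manifold of charge $d$ inducing these data on $T_mM=H$.*

Such a germ is tame. We will choose the data so that it continues analytically to a conical germ.

**4.2. Admissible spectra.** An *admissible spectrum* consists of integers
$$r\ge1,\qquad k\ge3,\qquad A\ge2r,\qquad B\ge0,\qquad A\equiv1,\ \ B\equiv0\pmod r,$$
and of integers $j_{i,c}\equiv c\pmod r$, indexed by $1\le i\le k$ and $c\in\mathbf Z/r$. Let $J$ be the family of the $2kr$ numbers $j_{i,c}$ and $B-j_{i,c}$. We require that
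$$j_{1,-1}=-A,\qquad j_{2,0}=-r,$$
and that all other members $j$ of $J$ satisfy
$$j\ge0,\qquad j+A-B>r. \tag{4.1}$$

**4.2.1. Proposition.** *For every admissible spectrum there is a conical germ of dimension $2kr$ on which $q$ has the eigenvalues $1+j/A$, $j\in J$. It has*
$$a=\frac Ar,\qquad d=2+\frac BA,\qquad \nu=\frac{A-B}r .$$
*If $\nu>0$, $g\ge2$ and $r$ divides $g-1$, the germ can be chosen so that $F_g:=\int\Omega^M_{g,0}$ has a pole along $t=0$.*

The proof occupies 4.3–4.5.

**4.3. A family of linear data.** Let $\mathbf C^{2k}$ have the standard scalar product and basis $\epsilon_1,\dots,\epsilon_{2k}$. Let $C=\mathrm{diag}(u_1,\dots,u_{2k})$, where the $u_l^r$ are nonzero and pairwise distinct. We will impose one more open condition on $u_1$ in 4.5. We need vectors $\lambda\in\mathbf C^{2k}$ such that
$$\lambda\cdot C^i\lambda=0,\qquad i=0,1,2,3. \tag{4.2}$$
Start with
$$\lambda_1=0,\qquad \lambda_l^{-2}=\prod_{l'\ne1,l}(u_l-u_{l'})\quad(l\ge2).$$
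Since $2k-1\ge5$, Lagrange interpolation gives (4.2).

The vectors $f_1=\lambda$ and $f_2=C\lambda$ span an isotropic plane in $\epsilon_1^\perp$. Choose dual vectors $f_1^*,f_2^*\in\epsilon_1^\perp$ spanning another isotropic plane. Then replace $f_2^*$ by $f_2^*+\epsilon_1-\frac12f_2$. This preserves all scalar products between the four vectors and gives
$$f_2^*\cdot\epsilon_1=1. \tag{4.3}$$
Complete them to a hyperbolic basis $f_1,\dots,f_k,f_1^*,\dots,f_k^*$. None of these choices involves $u_1$.

Now deform by putting $\lambda_1=\tau$. The equations (4.2) form a Vandermonde system for $\lambda_2^2,\dots,\lambda_5^2$. We keep the other coordinates fixed and get a solution $\lambda(\tau)$, holomorphic near $\tau=0$. By Witt's theorem, bases of isotropic planes form one orbit of the orthogonal group. So the hyperbolic basis deforms holomorphically as well, with $f_1=\lambda(\tau)$ and $f_2=C\lambda(\tau)$.

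Let $\zeta=\exp(2\pi\sqrt{-1}/r)$. Let $H$ have the orthonormal basis $\epsilon_{l,s}$, where $1\le l\le2k$ and $s\in\mathbf Z/r$. Put
$$U\epsilon_{l,s}=\zeta^su_l\,\epsilon_{l,s},\qquad v[c]=\sum_{l,s}\zeta^{cs}v_l\,\epsilon_{l,s}\quad(v\in\mathbf C^{2k},\ c\in\mathbf Z/r).$$
Then $Uv[c]=(Cv)[c+1]$. The product $\eta(v[c],v'[c'])$ is $r\,v\cdot v'$ if $c+c'=0$, and zero otherwise. Define a skew operator by
$$\mu f_i[c]=\frac{j_{i,c}-B/2}{A}\,f_i[c],\qquad \mu f_i^*[-c]=\frac{B/2-j_{i,c}}{A}\,f_i^*[-c],$$
and put $e=f_1[-1]$. Then $\mu e=-\frac d2e$ with $d=2+B/A$, and $q$ has the required eigenvalues. The vector $Ue=f_2[0]$ has $q$-eigenvalue $1-1/a$, where $a=A/r$.

The coordinates of $e$ are $\lambda_{l,s}=\zeta^{-s}\lambda_l$. For small $\tau\ne0$ they are all nonzero. So $e$ is cyclic, and 4.1 gives a germ $(M,m)$.

**4.4. Continuation to $t=0$.** The Euler field is affine, with linear part $1-q$, and its value at $m$ is the eigenvector $Ue$. Take the flat frame consisting of $e$, of $\partial_t=aUe$, and of the remaining eigenvectors $\partial_\alpha$ listed above. Choose the corresponding coordinates so that $m=(0,1,0)$. Then $E$ has the form (3.1), with $q_\alpha=1+j_\alpha/A$ and $j_\alpha\in J$.

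Since $e$ is the flat identity, $\Phi$ is the sum of a polynomial of degree $\le3$ and of
$$\Phi|_{x_0=0}=\sum_I\Phi_I(t)\,y^I .$$
The function $E\Phi-(3-d)\Phi$ is a polynomial of degree $\le2$. Hence $t\Phi_I'-w_I\Phi_I$ is a polynomial of degree $\le2-|I|$, where
$$w_I=\frac1r\Bigl(A-B+\sum_\alpha I_\alpha j_\alpha\Bigr).$$

For $I\ne0$, (4.1) gives $w_I>1\ge2-|I|$. Therefore $\Phi_I=c_It^{w_I}$ up to a polynomial of degree $\le2-|I|$.

For $I=0$ we get $\Phi_0'''(t)=\Phi_0'''(1)\,t^{\nu-3}$. Here $\Phi_0'''(1)=a^3\eta(U^3e,e)=0$ by (4.2). Thus
$$\Phi=(\text{polynomial of degree}\le3)+\sum_{I\ne0}c_I\,t^{w_I}y^I. \tag{4.4}$$

It remains to see that only integer exponents occur. Let $\sigma\epsilon_{l,s}=\epsilon_{l,s-1}$, so that $\sigma v[c]=\zeta^cv[c]$. This operator is orthogonal and commutes with $\mu$. Moreover,
$$\sigma U\sigma^{-1}=\zeta U,\qquad \sigma e=\zeta^{-1}e,\qquad \sigma Ue=Ue .$$
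Consider the potential $\zeta\,\Phi(m+\sigma v)$, as a function of $m+v$. It has the same metric, identity and Euler field as $\Phi$. Its operator $E\circ$ at $m$ is $\zeta\sigma^{-1}U\sigma=U$. By the uniqueness in 4.1, it equals $\Phi$ up to terms of degree $\le2$.

Now $\sigma$ fixes $t$ and multiplies $y_\alpha$ by $\zeta^{j_\alpha}$. Hence $c_I=0$ unless $1+\sum I_\alpha j_\alpha\equiv0\pmod r$. Since $A-B\equiv1$, this means that $w_I\in\mathbf Z$.

So (4.4) is a power series in $t$ and $y$. It converges for $t=1$ and small $y$, and $w_I$ grows at most linearly in $|I|$. Therefore it converges for $|t|<2$ and sufficiently small $y$. The axioms of a Frobenius manifold persist by analytic continuation.

On the $t$-axis the discriminant of $U$ is a monomial which is nonzero at $m$. Hence the germ at the origin is conical. This proves the first assertion of Proposition 4.2.1.

**4.5. The pole in genus $g$.** By homogeneity,
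$$F_g(0,t,0)=F_g(m)\,t^{-(g-1)\nu}.$$
So it suffices to arrange that $F_g(m)\ne0$. We will show that $F_g(m)$, as a function of $\tau$, has a pole at $\tau=0$.

The matrices $R_i$ at $m$ depend only on $U$ and $\mu$, so they are holomorphic at $\tau=0$. In the basis $\epsilon_{l,s}$, the only nonzero values of $\omega$ are
$$\omega_{h,n}(\epsilon_{l,s},\dots,\epsilon_{l,s})=\lambda_{l,s}^{\,2-2h-n}.$$
Expand the graph sum in this basis, so that each vertex gets a label $(l,s)$. Poles in $\tau$ come only from vertices with $l=1$.

Since $T(z)=O(z^2)$, a vertex of genus $h_v$ and valence $n_v$ carries at most $3h_v-3+n_v$ additional points. It therefore contributes a pole of order at most $5h_v-5+2n_v$, and this number is positive. For a graph of genus $g$ without legs,
$$\sum_v(5h_v-5+2n_v)=5g-5-\#\{\text{edges}\}.$$
So the coefficient of $\tau^{5-5g}$ comes only from the graph without edges, with $3g-3$ additional points. It equals
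$$\frac1{(3g-3)!}\int_{\overline{\mathcal M}_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2\ \cdot\sum_{s\in\mathbf Z/r}\zeta^{(5g-5)s}\,b_s^{\,3g-3},\qquad b_s=\eta(R_1e,\epsilon_{1,s})\big|_{\tau=0}. \tag{4.5}$$
The integral is positive, by the Painlevé I recursion for these numbers ([IZ]).

From $[R_1,U]=\mu$ and $\lambda_1=0$ we obtain
$$b_0=\sum_{l\ge2,\ s}\frac{\eta(\epsilon_{1,0},\mu\epsilon_{l,s})\,\zeta^{-s}\lambda_l}{\zeta^su_l-u_1},\qquad b_s=\zeta^{-2s}b_0 .$$
As $r$ divides $g-1$, the sum in (4.5) is $r\,b_0^{3g-3}$.

At $\tau=0$ neither $\mu$ nor $\lambda$ depends on $u_1$. Suppose that $b_0$ vanishes identically as a function of $u_1$. Its possible poles $\zeta^su_l$ are distinct, so $\eta(\epsilon_{1,0},\mu\epsilon_{l,s})=0$ for all $l\ge2$ and all $s$.

Applying powers of $\sigma$, we see that $\mu$ preserves the span of the $\epsilon_{1,s}$. Hence it preserves the line of $\sigma$-invariants $\mathbf C\,\epsilon_1[0]$ in this span. This line is not isotropic and $\mu$ is skew, so $\mu\,\epsilon_1[0]=0$. Then $\epsilon_1[0]$ is orthogonal to the image of $\mu$. But this image contains $f_2^*[0]$, whose eigenvalue is $(r+B/2)/A\ne0$. This contradicts (4.3).

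Thus for generic $u_1$ the coefficient (4.5) is nonzero. Then $F_g(m)\ne0$ for all small $\tau\ne0$, and Proposition 4.2.1 is proved. ∎

## §5. Spectra

**5.1. The genus one equation.** For an admissible spectrum, condition (0.1) becomes
$$\sum_{j\in J}\Bigl(j-\frac B2\Bigr)^2=\frac{2kr\,A\,(2A+B)}{12}. \tag{5.1}$$

**5.1.1. Lemma.** *For every $r\ge1$ there is an admissible spectrum with $k=12$ and $A=B+1$ satisfying (5.1).*

**Proof.** Put $b=80r-2$, $B=rb$ and $A=B+1$. Then (5.1) is equivalent to the vanishing of
$$L:=\frac1{r^2}\Bigl(\sum_{i,c}j_{i,c}\,(B-j_{i,c})+r(5B+2)\Bigr).$$
First let every $j_{i,c}$ be the representative of $c$ in $[r,2r-1]$. Summation gives
$$L=b(18r-1)-28r+18 .$$
Now make the following replacements, with integers $z_i\ge0$ to be chosen.

| Replacement | Change of $L$ |
|---|---|
| $j_{1,-1}$: from $2r-1$ to $-A$ | $-2b^2-2b-156$ |
| $j_{2,0}$: from $r$ to $-r$ | $-2b$ |
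| $j_{i,0}$, $3\le i\le10$: from $r$ to $r(b/2-z_i)$ | $2b^2-8b+8-\sum z_i^2$ |

The first line uses $b+2=80r$. The result is
$$L=1440r^2-1104r-104-\sum_{i=3}^{10}z_i^2 .$$
The integer $1440r^2-1104r-104$ is positive and less than $(38r)^2$. By Lagrange's four square theorem, we can achieve $L=0$ with $0\le z_i<38r$.

All $j_{i,c}$ other than $j_{1,-1}$ and $j_{2,0}$ then lie in $[r,B/2]$. So all members of $J$ other than these two are $\ge r$, and (4.1) holds. ∎

**5.2. Proof of Theorem 0.2.1.** Take $r=g-1$ and the spectrum of Lemma 5.1.1. Proposition 4.2.1 gives a conical germ of dimension $24(g-1)$, with $\nu=1/(g-1)$, on which $F_g$ has a pole. By 3.1, its caustic is the smooth hypersurface $t=0$.

The germ satisfies (0.1), and $(h-1)\nu<1$ for $h\le g-1$. By Theorems 0.2.3 and 0.2.2, it has a homogeneous extension with unit to genus $g-1$.

The class $\Omega^M_{g,0}$ is not holomorphic at the origin. By Theorem 0.2.2, the germ has no extension to genus $g$. ∎

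**5.3. Example: extension to all genera.** Take $r=1$, $k=11$, $A=B=6$, and
$$(j_{i,0})=(-6,\ -1,\ 2,\ 2,\ 3,\ 3,\ 3,\ 3,\ 3,\ 3,\ 3).$$
This spectrum is admissible, and both sides of (5.1) equal $198$. We get conical germs of dimension $22$ and charge $3$. By Theorem 0.2.3 they extend to homogeneous CohFTs of all genera with unit, although all $22$ idempotents merge along a smooth hypersurface.
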